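\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ker}{Ker}
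\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}

\title{Global Prym--Torelli for coverings with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:X\to C$ be a covering of degree $d$ of a curve of genus $g$, with ramification divisor of degree $r\ge0$. We prove that the polarized Prym variety determines $f$ when $d\ge5$ and $g$ is large in terms of $d$ and $r$. The covering need not be Galois and the curve need not be general. The statement fails for $d=2,3,4$, but in these degrees it holds as soon as the gonality of $C$ is large.
\end{abstract}

\section{Introduction}

Can a covering of curves be recovered from its polarized Prym variety? For a general covering this can often be decided by deformation or degeneration. The global question concerns every covering, and to our knowledge it has been answered positively only for special classes of Galois coverings. We answer it in large genus for coverings with any monodromy group.

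All curves are smooth, connected, projective and complex. Let $f:X\to C$ be a covering of degree $d\ge2$, where $C$ has genus $g\ge2$ and the ramification divisor has degree $r$. The Prym variety
\[
P=P(f):=\bigl[\Ker(\Nm_f:JX\to JC)\bigr]^0
\]
inherits a polarization $\Xi$ from $JX$. We write $\cP_{g,d,r}$ for the Prym map $[f]\mapsto[(P,\Xi)]$ on the set of isomorphism classes of \emph{all} such coverings.

The classical map $\cP_{g,2,0}$ is generically injective for $g\ge7$ \cite{FS,Kanev}, but the tetragonal construction prevents injectivity \cite{Donagi}. Double coverings with $r\ge6$ satisfy a global Torelli theorem \cite{Ikeda,NO}. In higher degree, our starting point is the work of Shatsila \cite{Sh}. Building on \cite{NOPS,BNOS}, it proves injectivity for \'etale cyclic coverings of hyperelliptic curves when $d\ge5$ is prime and $(d-1)(g-1)\ge7$. For \'etale cyclic coverings of arbitrary curves, Bor\'owka and Shatsila \cite{BS} prove generic injectivity for $d\ge3$ and $g\ge7$, and raise the question of global injectivity. These arguments in higher degree begin by recovering a group of automorphisms of $(P,\Xi)$. Our main result does not need such a group.

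\begin{theorem}\label{thm:main}
For every $d\ge5$ and $r\ge0$ there is an integer $g_0(d,r)$ such that $\cP_{g,d,r}$ is injective for all $g\ge g_0(d,r)$.
\end{theorem}

The bound on $d$ is sharp. Injectivity fails in arbitrarily large genus for $d=2$ by \cite{Donagi}, and for $d=3$ by Faber's trigonal construction \cite[\S9]{Faber}. We show in Proposition~\ref{prop:four} that $\cP_{g,4,2}$ is never injective. All these examples lie over curves of small gonality, and this is unavoidable.

\begin{theorem}\label{thm:gon}
For every $d\ge2$ and $r\ge0$ there is an integer $\gamma(d,r)$ with the following property. Let $f:X\to C$ and $f':X'\to C'$ be coverings with the same invariants $(g,d,r)$, and suppose that $C$ has gonality at least $\gamma(d,r)$. Then every polarized isomorphism $P(f')\to P(f)$ is induced, up to sign, by an isomorphism of coverings.
\end{theorem}

Donagi conjectured that the classical Prym map is injective away from curves with a $g^1_4$; plane sextics must also be excluded \cite{Verra}. Up to the value of the constant, Theorem~\ref{thm:gon} is the analogous statement for all degrees and monodromy groups. For $(d,r)=(2,0)$ it contradicts the main theorem of \cite{IL}, and Remark~\ref{rem:IL} identifies the step of that paper which fails. We do not compute $g_0$ or $\gamma$, so our results do not replace those of \cite{BNOS,BS,Sh} in small genus.

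Both proofs show that an isomorphism of Prym varieties comes from a correspondence whose degree is bounded independently of $g$. Such a correspondence gives an isometry of lattices, from which the covering can be read off. The bound is obtained in two different ways.

In large gonality we study linear relations among points of $P$ in $|\Xi|^\vee$. By \cite{BNR}, these are relations among theta functions of vector bundles on $C$. We prove that such relations link only bundles which differ by modifications of bounded degree (Theorem~\ref{thm:indep}), while the trace map of $f'$ produces many relations. The proof combines Fay's formula for the Szeg\H{o} kernel \cite{Fay} with an injectivity theorem for Petri maps; Petri maps of this kind were applied to theta divisors on general curves in \cite{HH}. In small gonality we apply theta-duality to curves that pass many times through the origin, of the kind used by Lazarsfeld \cite{Laz} to bound Seshadri constants.

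Section~\ref{sec:prelim} passes from correspondences to lattices. Section~\ref{sec:bundles} treats theta functions of vector bundles, and Section~\ref{sec:large} proves Theorem~\ref{thm:gon}. Section~\ref{sec:small} proves Theorem~\ref{thm:main} and gives the example in degree four.

\section{Preliminaries and bounded correspondences}\label{sec:prelim}

Both theorems are proved by contradiction, starting from a sequence of counterexamples with $d,r$ fixed and $g\to\infty$. To avoid extracting subsequences, we fix a nonprincipal ultrafilter on the index set. \emph{From now on every object is a sequence of objects, and every assertion is meant for almost all indices.} The words ``bounded'' and ``unbounded'' and the symbols $O$ and $o$ refer to this sequence. A bounded integer is almost everywhere constant, and we also call it \emph{fixed}. The letter $\varepsilon$ denotes a positive constant, and ``general'' is understood index by index.

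Gonality does not increase under a surjective map of curves. Hence its boundedness is preserved in both directions by coverings of bounded degree. On a curve of unbounded gonality, every rational function of bounded degree is constant.

Let $\Omega$ be an algebraic closure of a rational function field in one variable over $\CC$. For a curve $X$, let $X^\circ$ be its set of nonconstant $\Omega$-points. Finitely many such points are always \emph{defined over} some curve $T$ with $\CC(T)\subset\Omega$, that is, they are nonconstant maps $T\to X$. The group $\Aut(\Omega/\CC)$ acts transitively on $X^\circ$. If an invariant equivalence relation on $X^\circ$ has classes of finite size $n$, they are the fibers of a covering, obtained by normalizing the image of the induced map $X\to X^{(n)}$.

Let $\cD(X)$ be the free abelian group on $X^\circ$, with the scalar product $(\ ,\ )$ for which the points are orthonormal. A divisor $D=\sum n_pp\in\cD(X)_\QQ$ is \emph{bounded} if its number of points and the numerators and denominators of its coefficients are bounded. If its points are defined over $T$, its class is
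\[
\cl(D)=\sum n_pp_*\in\Hom(JT,JX)_\QQ .
\]
We regard classes as elements of $JX(\Omega)/JX(\CC)=\varinjlim\Hom(JT,JX)$, tensored with $\QQ$. A class is \emph{small} if it is the class of a bounded \emph{integral} divisor. A map $T\to JX$ with image in a translate of $W_m(X)-W_m(X)$, with $m$ bounded, has small class, because it lifts to $X^{2m}$ over a finite cover of $T$. Finally, a homomorphism $u:JT\to JX$ is \emph{bounded} if the eigenvalues of $u^\dagger u$ are bounded, where $\dagger$ is the adjoint for the principal polarizations.

For a covering $\rho$ put $e_\rho=1-\rho^*\rho_*/\deg\rho$, acting on divisors and on classes. Suppose that $X$ has bounded gonality. Among the maps of bounded degree from $X$ onto curves of bounded genus, choose one of least degree,
\[
\rho_X:X\longrightarrow X_0 .
\]
Every other such map factors through $\rho_X$, since by adjunction the image of $X$ in the product of the two targets has bounded genus. We put $\pi_X=e_{\rho_X}$. If $X$ has unbounded gonality, we put $\pi_X=1$. A divisor $D\in\cD(X)_\QQ$ is \emph{normalized} if it is bounded and $\pi_XD=D$.

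\begin{lemma}\label{lem:unique}
\begin{enumerate}
\item If $p:T\to X$ has bounded degree, then $p_*\pi_T=\pi_Xp_*$ and $p^*\pi_X=\pi_Tp^*$. If the gonalities are bounded, then $T$ maps onto $T_0\times_{X_0}X$.
\item A normalized divisor is determined by its class.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that the gonalities are bounded. Choose a primitive element of $\CC(T_0)/\CC(X_0)$ which is a function of bounded degree. The coefficients of its characteristic polynomial over $\CC(X)$ have bounded degree, so they lie in $\CC(X_0)$. The same then holds for its minimal polynomial. Thus $T_0\times_{X_0}X$ is irreducible, and $p$ maps each general fiber of $\rho_T$ onto a fiber of $\rho_X$ with constant multiplicity. This gives the first identity, and the second is its transpose.

(ii) Let $D$ be normalized and integral, with $\cl(D)=0$. For any two points $t,t_0$ of a curve of definition, $D(t)-D(t_0)$ is the divisor of a function of bounded degree, and so is killed by $\pi_X$. Hence $D(t)$ is independent of $t$. The points of $D$ are distinct nonconstant maps, so $D=0$.
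\end{proof}

In particular, a normalized divisor whose class is defined over $T$ is Galois invariant over $\CC(T)$. Its points are therefore defined over a cover of $T$ of bounded degree. The next lemma bounds their degrees, using the inequality behind Mumford's gap principle \cite{Mum}.

\begin{lemma}\label{lem:height}
Let $D$ be a normalized divisor on $X$ whose points are defined over $T$. If the homomorphism $\cl(D)$ is bounded, then these points are maps $T\to X$ of bounded degree.
\end{lemma}

\begin{proof}
For $p,q\in X^\circ$ defined over a cover $T'\to T$, consider the degree $h(p)$ of $p$, the trace $\langle p,q\rangle$ of $p_*q^*$ on $H_1(X)$ and, if $p\ne q$, the number $\iota(p,q)\ge0$ of coincidences counted with multiplicity. We divide all three by $\deg(T'/T)$. The pairing $\langle\ ,\ \rangle$ is positive semidefinite, and the Lefschetz formula gives
\[
\langle p,p\rangle=2g_Xh(p),\qquad \langle p,q\rangle=h(p)+h(q)-\iota(p,q)\quad(p\ne q).
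\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:coinc}
\iota(p,q)\le h(p)+h(q)+2g_X\sqrt{h(p)h(q)} .
\end{equation}

Let $D$ be any bounded integral divisor with $\cl(D)$ bounded, and let $p_1$ be a point of $D$ of maximal degree $b$. Suppose that $b$ and $g_X$ are unbounded. We construct a covering $\varpi:X\to X_1$ of bounded degree such that $\varpi_*D$ has fewer points than $D$ and still contains a map of unbounded degree. By repeating this we reach a curve of bounded genus on which the image of $D$ is nonzero. That is impossible for a normalized divisor, so the lemma will follow.

Write $D=D_+-D_-$ with effective parts of disjoint support. We may assume that $p_1$ occurs in $D_+$. Then
\[
\langle D_+,D_+\rangle\le\langle D,D\rangle+2\langle D_+,D_-\rangle\le O(g_X)+O(b)=o(g_Xb).
\]
As $\langle p_1,p_1\rangle=2g_Xb$, two distinct points of $D_+$ have $\iota\ge\varepsilon g_Xb$. Let $\Delta\subset X\times X$ be the curve they trace. Call $p,q\in X^\circ$ adjacent if $(p,q)$ or $(q,p)$ lies on $\Delta$. The ratios $h(p):h(q):\iota(p,q)$ are the same at all nonconstant points of $\Delta$. Hence adjacent points satisfy $\iota(p,q)\ge\varepsilon g_X\max(h(p),h(q))$, and \eqref{eq:coinc} shows that $h(p)$ and $h(q)$ are comparable.

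Suppose that $p$ occurs in $D_+$, that $h(p)$ is comparable to $b$, and that $q$ is adjacent to $p$. Then $q$ occurs in $D_+$. Otherwise $\langle D_+,q\rangle\le O(b)-\iota(p,q)$, whereas Cauchy--Schwarz gives $\langle D_+,q\rangle=o(g_Xb)$. Since $D_+$ has boundedly many points, boundedly many applications show that it contains the whole connected component of $p_1$ in the adjacency graph. The components of this graph are the fibers of a covering $\varpi$ of bounded degree at least two. The coefficient of $\varpi p_1$ in $\varpi_*D$ is positive, as required.
\end{proof}

We return to the covering $f:X\to C$. A \emph{column} is a fiber of $f$ in $X^\circ$. A \emph{block} is a fiber of $\rho_Cf$ if $C$ has bounded gonality, and a column otherwise. Put
\[
\VV=\{v\in\cD(X)_\QQ:\pi_Xv=v,\ f_*v=0\},\qquad \LL=\VV\cap\pi_X\cD(X).
\]
Both are orthogonal direct sums over the blocks. The space $\VV$ is spanned by the \emph{roots} $\pi_X(p-q)$, where $p\ne q$ lie in one column. Primes indicate the same objects for a second covering $f':X'\to C'$ with the same invariants, and $\phi:P'\to P$ denotes a polarized isomorphism.

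\begin{proposition}\label{prop:gamma}
Assume that $\pi_X\phi=\phi\pi_{X'}$, and that $\phi\cl(x-y)$ is small whenever $x,y$ lie in one column of $X'$. Then there is an $\Aut(\Omega/\CC)$-equivariant linear map $\Gamma:\VV'\to\VV$ with $\cl\circ\Gamma=\phi\circ\cl$. It sends roots to bounded elements of $\LL$, and it preserves the scalar product on each block.
\end{proposition}

\begin{proof}
For a root $a=\pi_{X'}(x-y)$, write $\phi\cl(x-y)=\cl(D)$ with $D$ bounded and integral, and put $\Gamma a=\pi_XD$. This is the unique normalized divisor with class $\phi\cl(a)$. By Lemma~\ref{lem:unique}, we have $f_*\Gamma a=0$, the assignment is equivariant, and it respects the linear relations among the roots of a block.

Fix a block. Choose a cover $T$ of $C'$ of bounded degree over which its points, and the points of the images of its roots, are defined. For two of its roots $a,b$, the fact that $\phi$ is polarized gives
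\begin{equation}\label{eq:rosati}
\cl(\Gamma b)^\dagger\cl(\Gamma a)=\cl(b)^\dagger\cl(a).
\end{equation}
Thus $\cl(\Gamma a)$ is bounded, and Lemma~\ref{lem:height} applies to $\Gamma a$ and $\Gamma b$. Write $\Gamma b=\sum n_qq$ and $b=\sum m_xx$. Then $\sum n_qq^*(\Gamma a)$ and $\sum m_xx^*(a)$ are normalized divisors on $T$. Their classes are the two sides of \eqref{eq:rosati}, so they are equal. Their coefficients at the identity map of $T$ are $(\Gamma a,\Gamma b)$ and $(a,b)$.
\end{proof}

\begin{lemma}\label{lem:finish}
Suppose that a column of $X'$ admits a bijection $x\mapsto p(x)$ onto a column of $X$, equivariant under the stabilizer of the first column. Then $p(x)=\psi\circ x$ for an isomorphism of coverings $\psi:X'\to X$.
\end{lemma}

\begin{proof}
The stabilizer of $x$ fixes $p(x)$, and the stabilizer of $f'x$ fixes $fp(x)$. Galois theory gives compatible maps $X'\to X$ and $C'\to C$. They are isomorphisms, because in each case the genera are equal and at least two.
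\end{proof}

\section{Theta functions of vector bundles}\label{sec:bundles}

Call a vector bundle $E$ on $C$ \emph{moderate} if $\rk E$ and $\chi(E)$ are bounded and the Euler characteristics of its subsheaves are bounded above. We form a category of moderate bundles, whose morphisms are the meromorphic bundle maps with polar divisor of bounded degree. The kernel and image of such a map have bounded $\chi$, because both values are bounded above and their sum is bounded. It follows that this category is abelian of finite length, that its subobjects are the subbundles with $\chi$ bounded below, and that $E\mapsto K_C\otimes E^\vee$ is a duality. We write $\approx$ for isomorphism in this category, and the words simple and semisimple refer to it. For line bundles of equal degree, $L\approx L'$ means that $L-L'\in W_m-W_m$ for a bounded $m$.

We often omit the sign $\otimes$ before line bundles. Since the tangent lines of $C\subset JC$ span the tangent space, a rational map on $\Pic^n(C)$ which is constant along a general translate of $C$ is constant. Part (i) of the next lemma is an argument of Raynaud \cite{Ray}.

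\begin{lemma}\label{lem:twist}
Let $E$ be a vector bundle on $C$.
\begin{enumerate}
\item If $EA$ is generically generated by sections for general $A\in\Pic^n(C)$, then $\chi(EA)\ge0$.
\item If $H^1(EA)=0$ for general $A\in\Pic^n(C)$, then $Z_{n+j}=\{A\in\Pic^{n+j}(C):H^1(EA)\ne0\}$ has codimension greater than $j$, for $j\ge0$. For general $B$ of degree at least $n+2j$, the map $H^0(EB)\to EB|_\Delta$ is onto for every effective divisor $\Delta$ of degree $j$.
\item If $E$ is moderate, then $H^0(EA^{-1})=H^1(EA)=0$ for general $A$ of sufficiently large fixed degree.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At a general $A$ all sections of $EA$ deform with $A$. So the pairing $H^0(EA)\otimes H^0(K_CE^\vee A^{-1})\to H^0(K_C)$ vanishes, and generic generation forces $H^1(EA)=0$.

(ii) We have $Z_{m+1}-C\subset Z_m$, and $\dim(Z-C)>\dim Z$ for every nonempty proper subvariety $Z$. This proves the first claim. The second follows because $Z_{\deg B-j}+W_j$ is a proper subset.

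(iii) Let $G_n(A)\subset E$ be the subbundle generically generated by $H^0(EA)$, for general $A$ of degree $n$. Then $G_n(A)\subset G_{n+1}(A(x))$. If $G_n\ne0$ for every fixed $n$, its rank is constant for $n\ll0$. The inclusion is then an equality, so $G_{n+1}$ is independent of $A$. Now (i) gives $\chi(G_{n+1})\ge-n-1$ for all $n\ll0$, a contradiction. The claim on $H^1$ follows by duality.
\end{proof}

\begin{lemma}\label{lem:push}
Let $f:X\to C$ have fixed $d$ and $r$, and let $L$ be a line bundle on $X$ with bounded $\chi$. Then $f_*L$ is moderate and semisimple. The line bundles $L'$ with $f_*L'\approx f_*L$ form at most $d$ classes under $\approx$.
\end{lemma}

\begin{proof}
The Galois closure $\tau:\widetilde X\to C$ has bounded ramification, so $\chi(\tau^*G)=\deg\tau\cdot\chi(G)+O(1)$ for bundles $G$ of bounded rank. The bundle $\tau^*f_*L$ embeds with bounded colength in the sum of the $d$ pullbacks of $L$. It is therefore moderate and semisimple. Hence $f_*L$ and $f^*f_*L$ are moderate, and averaging projectors over the Galois group shows that $f_*L$ is semisimple. By adjunction each $L'$ is a simple quotient of $f^*f_*L$, an object of length at most $d$.
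\end{proof}

\emph{In the rest of this section $C$ has unbounded gonality.} The characteristic polynomial of an endomorphism then has constant coefficients, so simple objects have only scalar endomorphisms. Let $F_1,\dots,F_s$ be pairwise nonisomorphic simple objects, with $s$ fixed. For vector spaces $V_i$ of bounded dimension, every subobject of $\bigoplus F_i\otimes V_i$ is thus of the form $\bigoplus F_i\otimes V_i'$.

\begin{proposition}\label{prop:petri}
Let $n,n'$ be sufficiently large fixed integers. For a general pair $(A,D)\in\Pic^n(C)\times C^{(n+n')}$ and $B=A^{-1}(D)$, the Petri map
\[
\mu:\bigoplus_iH^0(F_iA)\otimes H^0(K_CF_i^\vee B)\longrightarrow H^0(K_C(D))
\]
is injective.
\end{proposition}

\begin{proof}
\emph{Step 1: the values of the kernel.} View elements $\kappa\in\Ker\mu$ as sections on $C\times C$. For two points $y,x$ of $D$, their values $\kappa(y,x)$ define a subspace
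\[
Q\subset\bigoplus_iF_{i,y}\otimes F_{i,x}^\vee .
\]
Adding a general point $z$ to $D$ and to one of $A,B$ enlarges the kernel, and hence $Q$. So $\dim Q$ is nondecreasing in $n$ and $n'$, and is constant once both are large. In that range the inclusions are equalities. Adding $z$ to $B$ shows that $Q$ is independent of the other points of $D$. Adding $z$ to $A$ then shows that $Q$ is constant along general translates of $C$, and so is independent of $A$. Thus $Q=Q(y,x)$ depends only on $y$ and $x$.

Given general points $y',x'$, add $x'$ to $A$ and $y'$ to $B$. This shows that $\kappa(y',x')\in Q(y',x')$ for every $\kappa\in\Ker\mu$. Hence, for general $x$, the subbundle $Q(\cdot,x)$ of $\bigoplus F_i\otimes F_{i,x}^\vee$ is generically generated after twisting by a general $A$. It is a subobject by Lemma~\ref{lem:twist}(i). The same argument applies in the other variable, so
\[
Q(y,x)=\bigoplus_i F_{i,y}\otimes V_i=\bigoplus_i V_i'\otimes F_{i,x}^\vee
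\]
for suitable subspaces $V_i,V_i'$. Each summand is therefore zero or all of $F_{i,y}\otimes F_{i,x}^\vee$. Elements of $\Ker\mu$ have no component at an index of the first kind, and we discard those indices. We must show that none remains. Suppose that $F=F_1$ remains.

\emph{Step 2: slow growth of the image.} Write $N(A,B)$ for the image of $\mu$, a space of meromorphic differentials. As $Q$ is now the whole space, each tensor is congruent modulo $\Ker\mu$ to one vanishing at $(y,x)$. Hence, for general data,
\[
N(A(y),B(x))=N(A(y),B)+N(A,B(x)).
\]
Fix $A,B$ and put $B_m=B(x_1+\dots+x_m)$, with the $x_i$ general. Induction gives
\[
N(A(y),B_m)=N(A(y),B)+N(A,B_m).
\]
The number $c=\dim N(A(y),B)$ is independent of $m$. By Lemma~\ref{lem:twist} we can fix $m$ so that $V=H^0(K_CF^\vee B_m)$ restricts surjectively to every effective divisor of degree $c+1$. Put $N=N(A,B_m)$.

Consider the pairs $(I,\sigma)$, where $I\subset V$ has codimension $c$ and $\sigma$ is a meromorphic section of $FA$ with $\langle\sigma,I\rangle\subset N$. By the choice of $m$, every such $I$ generates $K_CF^\vee B_m$ generically. Moreover $\sigma$ has at most $c$ poles, since $c+1$ poles would impose $c+1$ independent conditions on $I$. For general $y$, a section of $FA(y)$ with a pole at $y$ belongs to such a pair, by the last displayed equality.

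\emph{Step 3: a moving pole.} Identify $\sigma$ with the linear map $I\to N$ that it induces. A linear map $\tau:I\to N$ arises in this way exactly when the sections $(v,\tau(v))$, $v\in I$, generate a sheaf of rank $\rk F$. Over a standard chart of the Grassmannian, the pairs are thus defined by equations of degree at most $\rk F+1$ in boundedly many variables. By B\'ezout's theorem, the irreducible components of this set have bounded degree.

For a given effective divisor $\Delta$, the condition $\sigma\in H^0(FA(\Delta))$ is closed, because $\sigma\mapsto\langle\sigma,\cdot\rangle|_I$ is injective for every $I$. Infinitely many points $y$ occur as poles. So on some component the polar divisor defines a nonconstant rational map to $C^{(j)}$, with $j\le c$. It remains nonconstant on a general linear curve section, which has bounded degree and hence bounded gonality. A cover of this curve of degree at most $j$ dominates $C$. This contradicts the unboundedness of the gonality of $C$.
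\end{proof}

Let $E$ be a vector bundle with $\chi(E)=0$. The determinant of cohomology gives a line bundle $\cM$ on $JC$, which depends only on $\rk E$ and $\det E$. It also gives a section $\theta_E$ of $\cM$, defined up to a nonzero scalar, which vanishes at $\lambda$ exactly when $H^0(E\lambda)\ne0$.

\begin{theorem}\label{thm:indep}
Let $E_j$ be boundedly many semisimple moderate bundles with $\chi=0$, all of the same rank and determinant. If $\sum c_j\theta_{E_j}=0$, then the partial sum over each class under $\approx$ vanishes.
\end{theorem}

\begin{proof}
We may assume that all $\theta_j=\theta_{E_j}$ are nonzero. When $E\lambda$ has no cohomology, define the Szeg\H{o} kernel by evaluation:
\[
S_E(x,y):E\lambda(y)|_y\xleftarrow{\ \sim\ }H^0(E\lambda(y))\longrightarrow E\lambda(y)|_x .
\]
Since the $E_j$ have the same determinant, the left side of Fay's identity
\[
\frac{\det S_{E_j}(x,y)}{\det S_{E_1}(x,y)}
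=\frac{\theta_j(\lambda+y-x)\,\theta_1(\lambda)}{\theta_1(\lambda+y-x)\,\theta_j(\lambda)}
\]
is a rational function on $JC\times C\times C$. To check the identity, note that $H^1(E_j\lambda(y))=0$ outside codimension two, by Lemma~\ref{lem:twist}(ii). There the two evaluation maps compute the cohomology of $E_j\lambda$ and $E_j\lambda(y-x)$. So both sides have the same divisor, and both equal $1$ when $x=y$. The given relation becomes
\begin{equation}\label{eq:szego}
\sum_jc_j\,\frac{\theta_j(\lambda)}{\theta_1(\lambda)}\,\det S_{E_j}(x,y)=0 .
\end{equation}

Fix isomorphisms $E_j\approx G_j=\bigoplus_iF_i^{m_{ij}}$. We can choose the $F_i$ so that $F_i\lambda$ has no cohomology for general $\lambda$: first twist by a bounded divisor to kill $H^1$, and then kill the sections one at a time by elementary modifications.

Choose general points $x_1,\dots,x_n,y_1,\dots,y_n$, with sum $D$ and with $n$ large and fixed. Choose bases of the fibers of the $F_i$, and local coordinates, at these points. The entries of the matrices $S_{F_i}(x_a,y_b)$ are then rational functions on the generalized Jacobian $J_D$, which parametrizes bundles $\lambda$ trivialized along $D$. We claim that they are algebraically independent. Indeed, put $A=\lambda(\sum y_b)$. Up to constant factors, they are the affine Grassmann coordinates of the subspaces $H^0(F_iA)\subset F_iA|_D$. The differential of the resulting map on $J_D$ is the cup product
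\[
H^1(\cO_C(-D))\longrightarrow\bigoplus_i\Hom\bigl(H^0(F_iA),H^1(F_iA(-D))\bigr),
\]
which is surjective by Proposition~\ref{prop:petri}.

We have $E_j\subset G_j(\Delta)$ for a bounded effective divisor $\Delta$ independent of $n$. Sections of $E_j\lambda(y_b)$ and $G_j\lambda(y_b)$ with the same polar part at $y_b$ differ by an element of $H^0(G_j\lambda(\Delta))$. Expanding in a basis of this space, we get
\[
S_{E_j}(x_a,y_b)=S_{G_j}(x_a,y_b)+R_j(a,b),\qquad R_j(a,b)=\sum_\nu u_{j\nu}(a)\otimes v_{j\nu}(b),
\]
where the number of terms is independent of $n$. So the entries of all the $R_j(a,b)$ and the ratios $\theta_j/\theta_1$ lie in a subfield $\Bbbk\subset\CC(J_D)$ whose transcendence degree grows at most linearly in $n$. Take $n$ so large that it is less than $n^2$. Then for some pair $(a,b)$ the entries of the matrices $Z_i=S_{F_i}(x_a,y_b)$ are algebraically independent over $\Bbbk$.

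At this pair, \eqref{eq:szego} is a polynomial identity in the $Z_i$ over $\Bbbk$. Its part of top degree is
\[
\sum_jc_jw_j\frac{\theta_j}{\theta_1}\prod_i(\det Z_i)^{m_{ij}}=0,
\]
where the constants $w_j\in\CC^*$ account for the chosen bases. Hence $\sum c_jw_j\theta_j=0$ over each class. If $E_j\approx E_{j'}$, then $w_j/w_{j'}$ is the ratio of the values at $x_a$ and $y_b$ of the determinant of the chosen isomorphism between them. That determinant is a rational function of bounded degree, so it is constant, and $w_j=w_{j'}$.
\end{proof}

\section{Linear relations on the Prym and the proof of Theorem \ref{thm:gon}}\label{sec:large}

A fiber of $\Nm_f$ in $\Pic^{g_X-1}(X)$ consists of $|\Ker f^*|\le d$ translates of $P$. For $L$ in such a fiber, the bundles $f_*L$ have $\chi=0$ and constant determinant. The sections $\theta_L:=\theta_{f_*L}$ therefore lie in one space $H^0(JC,\cM)$. The section $\theta_L$ is the pullback of the equation of $\Theta=W_{g_X-1}(X)$ under $\lambda\mapsto L+f^*\lambda$. Part (i) below is due to Beauville, Narasimhan and Ramanan \cite{BNR}.

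\begin{lemma}\label{lem:BNR}
\begin{enumerate}
\item Let $\Xi_L$ be the restriction of $\cO(\Theta)$ to $L+P\simeq P$. There is an injective linear map $H^0(P,\Xi_L)^\vee\to H^0(JC,\cM)$ sending evaluation at $z$ to $\theta_{L+z}$, up to a nonzero scalar.
\item The images of these maps for the different components of the fiber form a direct sum.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J=f^*JC$. The pullback of $\cO(\Theta)$ to $P\times J$ is an exterior product, and the kernel of $P\times J\to JX$ projects onto $K(\Xi)$ \cite[\S12.1]{BL}. The pulled-back theta section is invariant under this kernel. Its restrictions to the slices $P\times\{\beta\}$ therefore span a nonzero subspace of $H^0(P,\Xi_L)$ which is stable under the theta group. By irreducibility this is the whole space, which gives (i).

Since $P$ is the kernel of $JX\to\widehat J$, different components give nonisomorphic restrictions of $\cO(\Theta)$ to $J$. These all pull back to $\cM$. Their sections therefore pull back to different eigenspaces of $\Ker f^*$, which gives (ii).
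\end{proof}

Given $L_0'\in\Pic^{g_X-1}(X')$, we can choose $L_0$ with $\phi^*\Xi_{L_0}\simeq\Xi_{L_0'}$, because algebraically equivalent ample line bundles are translates of each other. By (i), suitably scaled sections $\theta_{L_0'+z}$ and $\theta_{L_0+\phi(z)}$, for $z\in P'$, then satisfy \emph{the same linear relations}.

\begin{proposition}\label{prop:smalllarge}
If $C$ has unbounded gonality, then $\phi\cl(x-y)$ is small for all $x,y$ in one column of $X'$.
\end{proposition}

\begin{proof}
The pairs for which the conclusion holds form an invariant equivalence relation. Its classes are the fibers of the first map in a factorization $X'\to Y\to C'$. Suppose that $e=\deg(Y/C')\ge2$. We bound the dimension of a space of theta functions from above using $f'$, and from below using $f$.

\emph{Upper bound.} Fix a large integer $k$. For $\alpha\in\Pic^{g-1-k}(C')$ and $Z\in\{C',Y,X'\}$, put $U_Z=H^0(Z,K_Z\otimes\alpha^{-1})$. By Lemmas~\ref{lem:twist} and~\ref{lem:push}, $H^0(f'^*\alpha)=0$ for $\alpha$ outside a set of codimension two. For such $\alpha$, the three spaces have fixed dimensions $k$, $M\ge ek$ and $N=dk+r/2$. Taking kernels of the trace maps, we write
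\[
U_{X'}=U_Y\oplus U_{X'/Y},\qquad U_Y=U_{C'}\oplus U_{Y/C'} .
\]

Choose very general points $c_1,\dots,c_N\in C'$. For a tuple $\bx=(x_1,\dots,x_N)$ with $f'(x_j)=c_j$, put
\[
\delta(\bx)=\det\Bigl(U_{X'}\longrightarrow\bigoplus_j(K_{C'}\alpha^{-1})|_{c_j}\Bigr),
\]
where the map is evaluation at the $x_j$. This map computes the cohomology of the Serre dual of $f'^*\alpha(\sum x_j)$. Write $\alpha=\alpha_0\lambda$ with $\alpha_0$ fixed. As a function of $\lambda$, the determinant $\delta(\bx)$ is then the section $\theta_{L_\bx}$, where $L_\bx=f'^*\alpha_0(\sum x_j)$. All the $L_\bx$ have the same norm.

Keep $x_{M+1},\dots,x_N$ fixed. For each of the $e^M$ tuples $\by\in Y^M$ over $(c_1,\dots,c_M)$, let $\tau(\by)$ be the sum of the $\delta(\bx)$ with $(x_1,\dots,x_M)$ lying over $\by$. By multilinearity, this sum replaces the first $M$ evaluations by traces, which vanish on $U_{X'/Y}$. Up to a common nonzero constant, therefore,
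\[
\tau(\by)=\det\bigl(U_Y\text{ at }y_1,\dots,y_M\bigr)\cdot\det\bigl(U_{X'/Y}\text{ at }x_{M+1},\dots,x_N\bigr).
\]
In particular $\tau(\by)\ne0$. On a fiber of $Y\to C'$, the elements of $U_{C'}$ are constant and those of $U_{Y/C'}$ have sum zero. So for each $\alpha$, the function $\by\mapsto\tau(\by)(\alpha)$ is a sum of products of $k$ constant functions and $M-k$ functions of sum zero. It follows that
\[
\dim\operatorname{span}\{\tau(\by)\}\le\binom Mk(e-1)^{M-k}<\frac{e^M}{d^2}.
\]
The last inequality holds for large $k$, because the largest probability in the binomial distribution with parameters $M$ and $1/e$ tends to zero as $M\to\infty$.

\emph{Lower bound.} By Lemma~\ref{lem:BNR}(ii), there is a linear projection which keeps only the terms $\delta(\bx)$ with $L_\bx$ in a given component $L_0'+P'$. For some component, at least $e^M/d$ of the projected vectors $\bar\tau(\by)$ are nonzero. For $L_\bx$ in this component put
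\[
\Phi(\bx)=L_0+\phi(L_\bx-L_0').
\]
As noted above, we may regard $\bar\tau(\by)$ as a combination of the $\theta_{\Phi(\bx)}$ with $\bx$ over $\by$.

Suppose that $\Phi(\bx)\approx\Phi(\bx')$. Then $\phi(\sum(x_j-x_j'))\in W_m(X)-W_m(X)$ for a bounded $m$. Let $Z_j$ be the component of $X'\times_{C'}X'$ through $(x_j,x_j')$. Since the $c_j$ are very general, the inclusion holds on all of $\prod Z_j$. Varying one coordinate at a time, we see that each $Z_j$ gives a small class. Hence $\bx$ and $\bx'$ lie over the same $\by$.

By Theorem~\ref{thm:indep}, the span of the $\theta_{\Phi(\bx)}$ is a direct sum indexed by the classes of the bundles $f_*\Phi(\bx)$. By Lemma~\ref{lem:push} and the previous paragraph, at most $d$ of the $\bar\tau(\by)$ have a nonzero component in any one summand. Choose a nonzero $\bar\tau(\by)$ and a summand in which it has a nonzero component, discard all vectors with a nonzero component there, and repeat. This produces at least $e^M/d^2$ linearly independent vectors, contradicting the upper bound.
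\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gon}]
If the theorem fails, there is a sequence of counterexamples $\phi$ in which $C$ has unbounded gonality. By Proposition~\ref{prop:smalllarge}, each $\phi\cl(x-y)$ is the class of a normalized integral divisor. Not all these classes vanish, because the images of the $\cl(x-y)$ generate $P'$. So a cover of $C'$ of bounded degree dominates $X$, and $C'$ also has unbounded gonality. Thus $\pi_X$ and $\pi_{X'}$ are the identity, and Proposition~\ref{prop:gamma} applies.

Here $\LL$ is an orthogonal sum of root lattices $A_{d-1}$, one for each column. The map $\Gamma$ embeds the lattice $A_{d-1}$ of a column of $X'$ isometrically in $\LL$, and so maps it onto one summand. Every isometry of $A_{d-1}$ is a permutation up to sign. Hence
\[
\Gamma(x-y)=\pm\bigl(p(x)-p(y)\bigr)
\]
for a bijection $p$ onto a column of $X$. The sign and the bijection are unique, provided we take the sign $+$ when $d=2$. So $p$ is equivariant, and Lemma~\ref{lem:finish} gives an isomorphism of coverings $\psi$. The maps $\phi$ and $\pm\psi_*$ agree on all the classes $\cl(x-y)$, so they are equal. This is the required contradiction.
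\end{proof}

\begin{remark}\label{rem:IL}
The paper \cite{IL} applies the tetragonal construction over a base curve $Y$ of positive genus. It obtains coverings $a:\widetilde C_1\to Y$ and $b:\widetilde X\to Y$, and a homomorphism $s:J\widetilde C_1\to J\widetilde X$ whose restriction $P_1\to P$ multiplies the polarization by $4$. In Section~3 of the arXiv version it is deduced that $s|_{P_1}$ is divisible by $2$. But the polarizations only show that its kernel is a maximal isotropic subgroup of $P_1[4]$. In fact, if $\sigma$ is the covering involution of $\widetilde C_1$, the definition of $s$ gives
\[
s\circ(1-\sigma)=2s-b^*a_* .
\]
If neither $a$ nor $b$ factors through a nontrivial \'etale cover of $Y$, then $a_*$ is surjective and $b^*$ is injective on $2$-torsion. Then $b^*a_*$ is not divisible by $2$, and neither is $s|_{P_1}$.
\end{remark}

\section{Theta-duality and the proof of Theorem \ref{thm:main}}\label{sec:small}

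It remains to treat curves of bounded gonality. We use the classical description of the theta-dual of $W_n(T)$, which follows from Riemann--Roch: for $0\le n\le g_T-1$, if $\xi+W_n(T)\subset W_{g_T-1}(T)$, then $\xi\in W_{g_T-1-n}(T)$.

\begin{proposition}\label{prop:smallsmall}
Let $T$ and $X$ have bounded gonality. Then every bounded homomorphism $u:JT\to JX$ is small and satisfies $\pi_Xu=u\pi_T$.
\end{proposition}

\begin{proof}
We prove smallness by induction on $\deg\rho_X$. If $X$ has bounded genus, every class is small. Otherwise, by the Hurwitz formula, some nondiagonal component of $X\times_{X_0}X$ meets the diagonal in at least $\varepsilon g_X$ points. Let $(p,q):S\to X\times X$ be its normalization, and call a point of $S$, or of a cover of $S$, \emph{special} if $p=q$ there.

Let $\varpi:X\to X_1$ be the quotient by the equivalence relation that $S$ generates. Since $S$ meets the diagonal, $p$ and $q$ agree in any intermediate curve which is \'etale over $X_1$. Hence there is no such curve other than $X_1$, and $\varpi^*:JX_1\to JX$ is injective \cite[Proposition 11.4.3]{BL}.

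\emph{Step 1: theta-duality.} The map
\[
v:S\longrightarrow JT,\qquad v(s)=u^\dagger\bigl(p(s)-q(s)\bigr)
\]
induces a bounded homomorphism which factors through $JX$. Its degree against the theta divisor is therefore $O(g_X)$. It sends all special points to $0$. Let $H$ be a pencil of bounded degree $n$ on $T$, and fix $m$ so that $m\varepsilon g_X$ exceeds the degree of $v$.

Assume first that $g_T>mn$. By Riemann's singularity theorem, $W_{g_T-1}$ has multiplicity greater than $m$ at every point $\xi\in mH+W_{g_T-1-mn}$. Comparing degrees gives $\xi+v(S)\subset W_{g_T-1}$. By theta-duality, $v(S)+mH\subset W_{mn}$. So $v$ has small class, and this is also true when $g_T\le mn$. Write $u^\dagger\cl(p-q)=\cl(D')$ with $D'$ bounded and integral.

The map $\rho_{T*}v:S\to JT_0$ has bounded degree, since $T_0$ has bounded genus. It takes the value $0$ unboundedly often, so it is constant. Thus $B(p,q):=\pi_TD'$ is the normalized divisor with class $u^\dagger\cl(p-q)$. By Lemma~\ref{lem:height}, its points are maps of bounded degree from a cover $S'\to S$ of bounded degree.

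\emph{Step 2: $B(p,q)$ is integral.} Write $B(p,q)=D'-\rho_T^*G$, where $G=\rho_{T*}D'/\deg\rho_T$. For special points $s$ and $s'$, the divisor $D'(s)-D'(s')$ belongs to a function of bounded degree. So it is the pullback of an integral divisor on $T_0$, and $G(s)-G(s')$ is integral.

Let $\gamma_1,\gamma_2,\dots$ be the points of $G$ with nonintegral coefficients, and suppose that there is at least one. They lie under points of $B(p,q)$, so they are maps $S'\to T_0$ of bounded degree. By \eqref{eq:coinc}, any two of them agree at only boundedly many points. Fix $s'$. For all but boundedly many special $s$, the point $\gamma_1(s)$ has a nonintegral coefficient in $G(s)$, and so is one of the $\gamma_i(s')$. This is impossible, because $\gamma_1$ has bounded degree.

\emph{Step 3: descent to $X_1$.} By addition, there is an integral normalized divisor $B(x,y)$ with class $u^\dagger\cl(x-y)$ for all $x,y\in X^\circ$ in one fiber of $\varpi$. Let $B(x)$ be its average over $y$. By uniqueness, $B(x,y)=B(x)-B(y)$, and $x\mapsto B(x)$ is equivariant. So $B$ is a $\QQ$-divisor on $X\times T$, with components of bounded bidegree, which induces $u^\dagger e_\varpi$.

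Its transpose, evaluated at the generic point of $T$, is a bounded divisor $D_1$ on $X$ with class $e_\varpi u$. By Step 2, the coefficients of $D_1$ along a fiber of $\varpi$ are congruent modulo $\ZZ$. Hence $D=\lfloor D_1\rfloor$ differs from $D_1$ by a pullback from $X_1$, and $e_\varpi(u-\cl D)=0$. As $\varpi^*$ is injective,
\[
u=\cl(D)+\varpi^*u_1,
\]
where $u_1:JT'\to JX_1$ is a bounded homomorphism and $T'\to T$ has bounded degree. By induction $u_1$ is small, and so is $u$.

Finally, $\pi_Xu$ is now the class of a normalized divisor. Lemmas~\ref{lem:height} and~\ref{lem:unique}(i) give $\pi_Xu=\pi_Xu\pi_T$. The same statement for $u^\dagger$ gives $u\pi_T=\pi_Xu\pi_T$.
\end{proof}

We next describe $\LL$ when $C$ has bounded gonality and unbounded genus. Call the fibers of $\rho_X$ \emph{rows}. A block consists of $l=\deg\rho_C\ge2$ columns, and also of $e\ge1$ rows. By Lemma~\ref{lem:unique}(i), each of its rows meets each of its columns in a \emph{cell} of the same size $b$. So $d=eb$, and rows have size $k=lb$. The space $\VV$ consists of the vectors with zero row sums and zero column sums, and each block contributes
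\begin{equation}\label{eq:dim}
l(d-1)-e+1
\end{equation}
dimensions. A vector of $\VV$ lies in $\LL$ when its entries in each row are congruent modulo $\ZZ$.

Put $w_p=\pi_Xp$, and call the vectors $\pm w_p$ \emph{signed points}. Within a row, $(w_p,w_q)=\delta_{pq}-1/k$. A root $w_p-w_q$ is \emph{inner} if $p,q$ lie in one cell, and \emph{outer} otherwise. Its square is $2$ in the first case and $2-2/k$ in the second.

\begin{lemma}\label{lem:short}
Let $v\in\LL$.
\begin{enumerate}
\item A nonzero row component of $v$ has square at least $1-1/k$, with equality only for signed points.
\item If $v$ lies in one row, then $(v,v)\in lj(b-j)/b+2\ZZ_{\ge0}$ for some $0\le j<b$, and $j=0$ exactly when $v$ is integral.
\item If $(v,v)<2$, then $v$ lies in one block.
\item If $(v,v)=2-2/k$, then $v$ is a sum of two signed points from different rows.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a vector with $n$ entries of sum zero, all congruent to $-j/n$ modulo $\ZZ$, where $0\le j<n$. Its square lies in $j(n-j)/n+2\ZZ_{\ge0}$, and the least value is attained only when all entries are $-j/n$ or $1-j/n$. Applying this to a row gives (i), and applying it to the $l$ cells of a row gives (ii). By (i) and (ii), each nonzero block component has square at least $1$, which gives (iii). For (iv) we need only exclude that $v$ lies in one row. In that case $l^2j(b-j)=2(lb-1)$. This forces $l=2$, and is then impossible modulo $4$.
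\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\phi:P'\to P$ is a sequence of polarized isomorphisms with $f\not\simeq f'$ and $g\to\infty$. By Theorem~\ref{thm:gon}, both $C$ and $C'$ have bounded gonality. Apply Proposition~\ref{prop:smallsmall} to the homomorphisms $\phi\cl(x-y)$ and $\phi\circ(d-f'^*f'_*)$. This verifies the hypotheses of Proposition~\ref{prop:gamma}. The resulting map $\Gamma$ is bijective, since $\phi^{-1}$ provides its inverse. We abbreviate $\Gamma(w_x-w_y)$ to $\Gamma(x-y)$. It suffices to construct a bijection as in Lemma~\ref{lem:finish}.

If $e'\ge2$, the outer roots of a block of $X'$ span its part of $\VV'$. They cannot be split into two mutually orthogonal sets, because two outer roots with a common row are never orthogonal. By Lemma~\ref{lem:short}(iii), we obtain:
\begin{equation}\label{eq:blocks}
\text{if $e'\ge2$, then $\Gamma$ maps each block of $X'$ into a block of $X$.}
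\end{equation}

\emph{Case 1: $e=1$ or $e'=1$.} By symmetry, assume that $e=1$, so $b=d\ge5$. By Lemma~\ref{lem:short}(ii), a nonzero vector of $\LL$ with square at most $2$ is a root, unless $l=2$ and its square is $2-2/d$. Suppose that $e'\ge2$. The images of the outer roots show that $l=2$ and $k'=d$, that is, $l'=e'$. By \eqref{eq:dim}, \eqref{eq:blocks} and the bijectivity of $\Gamma$, the number $e'(d-2)+1$ divides $2d-2$. This is impossible, so $e'=1$. Then $\Gamma$ maps roots to roots, and we conclude as in the proof of Theorem~\ref{thm:gon}.

From now on $e,e'\ge2$. Applying \eqref{eq:blocks} in both directions gives $l(d-1)-e=l'(d-1)-e'$. As $|e-e'|<d-1$, we get $(e,l,b)=(e',l',b')$. So Lemma~\ref{lem:short}(iv) applies to the image of every outer root. Fix a column of $X'$.

\emph{Case 2: $b=1$.} The part of $\VV$ in a block is $U_l\otimes U_d$, where $U_n\subset\QQ^n$ is the hyperplane of sum zero. Let $\omega_c\in U_l$ be the projection of the basis vector of the column $c$. The image of a root has the form $\omega_c\otimes\alpha$, with $\alpha$ a root of $A_{d-1}$.

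Let $x_1,\dots,x_d$ be our column. The linearly independent tensors $\Gamma(x_1-x_j)$, $j\ge2$, have rank one, and so do their differences. Hence they all share a factor, up to scalars. If it is the second factor, their first factors are $d-1\ge4$ independent vectors $\pm\omega_c$ at mutual angles $\pi/3$. The cosine between distinct $\omega_c$ is $-1/(l-1)$, so $l=3$, contradicting $\dim U_3=2$. They therefore share the first factor. This means that
\[
\Gamma(x-y)=\pm\bigl(w_{p(x)}-w_{p(y)}\bigr)
\]
for a bijection $p$ onto a column of $X$. For $l\ge3$ the sign and $p$ are unique. For $l=2$ the two vectors $\omega_c$ are opposite, and there is a unique $p$ giving the sign $+$. In both cases $p$ is equivariant.

\emph{Case 3: $b\ge2$.} Now $k\ge4$. Two signed points in one row have scalar product $\pm1/k$ or $\pm(1-1/k)$. Let $x\ne x'$ lie in one cell of our column, and let $y$ lie in another. The vectors $\Gamma(x-y)$ and $\Gamma(x'-y)$ have scalar product $1-2/k$. This is nonzero and is none of the four values above, so they occupy the same two rows.

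We claim that their difference $\Gamma(x-x')$ lies in one row. If $e=2$, then $b\ge3$ and $k\ge6$. So $1-2/k>2/k$, and the two vectors must share a signed point. If $e\ge3$, take $z$ in a third cell. The scalar product of $\Gamma(x-y)$ and $\Gamma(x-z)$ is $1-1/k$, which is not a sum of two of the four values. These two vectors thus have exactly one common row, and it contains the support of $\Gamma(x-x')$. This proves the claim.

The inner roots of the cell of $x$ form an irreducible root system, so they all map to one row $R(x)$. The vector $\Gamma(x-y)$ meets both $R(x)$ and $R(y)$, since it is not orthogonal to the images of the inner roots of either cell. These two rows are distinct. Otherwise, take $y'\ne y$ in the cell of $y$. Then $\Gamma(x-y)-\Gamma(x'-y')$ lies in one row and so is a difference of two signed points. But it has square $4$, which is too large.

Let $\eta(x)$ be the component of $\Gamma(x-y)$ in $R(x)$. By additivity it is independent of $y$, and $\Gamma(x-y)=\eta(x)-\eta(y)$. We can write $\eta(x)=\pm w_{p(x)}$ in a unique way, since $k\ge3$. The construction is equivariant and the stabilizer of the column acts transitively on it, so the sign is constant. Hence $p$ is injective, and $f_*\Gamma(x-y)=0$ shows that its image is a column.

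In every case Lemma~\ref{lem:finish} gives $f\simeq f'$, a contradiction.
\end{proof}

\subsection*{The exceptional degree $d=4$}

The argument in Case 3 breaks down for $e=l=b=2$. This reflects an actual failure of injectivity.

\begin{proposition}\label{prop:four}
The map $\cP_{g,4,2}$ is not injective for any $g\ge2$.
\end{proposition}

\begin{proof}
Let $G(t)$ be a general polynomial of degree $2g$, and let $H$ be the curve $y^2=G(t)$, with the involution $\iota:y\mapsto-y$. Choose points $p,q\in H$ over $t=0,1$, and a function $\varphi$ on $H$ whose divisor is congruent to $p+q$ modulo $2$. Then $\varphi\cdot\iota^*\varphi$ equals $t(t-1)$ times a square. Define
\[
\CC(X)=\CC(H)\bigl(\sqrt\varphi,\sqrt t\bigr),\qquad \CC(X')=\CC(H)\bigl(\sqrt\varphi,\sqrt{t-1}\bigr).
\]
These curves are coverings of degree four of the nonisomorphic curves
\[
C:z^2=tG(t),\qquad C':z^2=(t-1)G(t)
\]
of genus $g$. Each of $X,X'$ has five branch points over $H$, and the Hurwitz formula gives $r=2$.

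Let $a_i:Y_i\to H$, for $i=1,2,3$, be the double covers defined by $\sqrt\varphi$, $\sqrt{t\varphi}$ and $\sqrt t$, and write $Y_i=X/\tau_i$. The Prym variety of $a_3$ is the image of $JC$. Hence $P$ is the image of $JY_1\times JY_2\to JX$, and $\Xi$ pulls back to
\[
\begin{pmatrix}2&a_1^*a_{2*}\\ a_2^*a_{1*}&2\end{pmatrix}.
\]

We claim that the kernel of this map is $\{(a_1^*M,-a_2^*M):M\in JH\}$. Let $L\in JX$ be a pullback from both $Y_1$ and $Y_2$. The resulting lifts of $\tau_1$ and $\tau_2$ to $L$ commute, because $\tau_1$ permutes the fixed points of $\tau_2$, and $\tau_2$ acts trivially on the fibers there. So $L$, with this action, is given by an invariant divisor with even multiplicities at the fixed points of $\tau_1$ and $\tau_2$. The only other ramification points are the two points over $q$. The degree of the divisor is zero modulo $4$, so the multiplicity there is also even. Thus the divisor descends to $H$, which proves the claim.

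The same description applies to $P'$, with $p$ and $q$ exchanged. Since $(t-1)\varphi$ equals $\iota^*(t\varphi)$ modulo squares, the only change is that $a_2$ is replaced by $\iota a_2$. As $\iota$ acts by $-1$ on $JH$, the automorphism $(1,-1)$ of $JY_1\times JY_2$ induces a polarized isomorphism $P'\simeq P$.
\end{proof}

\end{document}
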